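\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bz}{\mathbf{z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On affine subspaces of power residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\F_{p^n}$, where $p$ is fixed and $n$ is a large prime. We show that a nontrivial multiplicative character of $F$ cannot be constant on an affine subspace of dimension $n^{1-\kappa}$, where $\kappa>0$ depends only on $p$. In particular, for odd $p$, a run of consecutive quadratic residues modulo an irreducible $Q\in\F_p[t]$ of large prime degree has length at most $\exp(O((\log|Q|)^{1-\kappa}))$.
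\end{abstract}

\maketitle

\section{Introduction}

An old problem asks how many consecutive integers can all be quadratic residues modulo a prime $Q$. The answer is expected to be $Q^{o(1)}$, and Burgess \cite{Bu} obtained $Q^{1/4+o(1)}$. If one replaces $\Z$ by $\F_p[t]$, the residue field becomes $\F_{p^n}$ and an interval becomes an affine subspace over $\F_p$. This suggests asking how large an arbitrary affine subspace of $\F_{p^n}$ can be if a multiplicative character is constant on it. In computer science this is the question of how good an \emph{affine disperser} a character is.

Gauss sums show that such a subspace has dimension at most $n/2$. For intervals, the function field form of Burgess' bound \cite{Hsu} gives $(1/4+o(1))n$. More is known over a large base field $\F_q$. Sawin and Shusterman \cite{SS} obtain cancellation on intervals of dimension $\varepsilon n$ when $q>e^2/\varepsilon^2$, and Reis \cite{Re} treats affine spaces when $q$ is large in terms of $n$. Over a fixed base field, these results all require the dimension to be proportional to $n$. We save a power of $n$.

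Throughout, $p$ is a fixed prime, $n$ is a prime which is large in terms of $p$, and $\chi$ is a nontrivial multiplicative character of $F=\F_{p^n}$, with $\chi(0)=0$. Subspaces and dimensions are over $\F_p$ unless we say otherwise, and logarithms are to base $p$.

\begin{theorem}\label{Main}
There is $\kappa=\kappa(p)>0$ such that $\chi$ takes at least two distinct nonzero values on every affine subspace of $F$ of dimension at least $n^{1-\kappa}$.
\end{theorem}

Thus for odd $p$, and $Q\in\F_p[t]$ irreducible of degree $n$, every interval $\{a+g:\deg g<n^{1-\kappa}\}$ contains both a quadratic residue and a non-residue modulo $Q$. Likewise, one may prescribe any $n-\lceil n^{1-\kappa}\rceil$ coordinates of a square, or of a non-square, in any basis of $F$. For this digit problem see Swaenepoel \cite{Sw}.

We deduce Theorem \ref{Main} from a count of much smaller subspaces. Call a linear subspace \emph{monochromatic} if $\chi$ is constant on one of its cosets. Let $\cF_\ell$ be the set of linearly independent $\ell$-tuples in $F$ with monochromatic span, and put
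\[f(\ell)=\log|\cF_\ell|.\]
Trivially $f(\ell)\le\ell n$, and Weil's bound gives roughly $\ell n/2$.

\begin{theorem}\label{Count}
There are $C,\gamma>0$, depending only on $p$, such that
\[f(\ell)\le C\ell n\left(\frac{\log n}{\ell}\right)^{\gamma}\qquad\text{for }\log n\le\ell\le n^{1/5}.\]
\end{theorem}

Both theorems are proved in Section \ref{Proof}. They do not give cancellation in character sums, and some hypothesis on $n$ is necessary. We return to these points in Section \ref{Limits}.

The argument has three parts. Section \ref{Additive} shows that monochromatic subspaces are closed under a quotient operation. Section \ref{Rigid} is algebraic, and shows that there cannot be too many additive polynomials which nearly carry given subspaces into one another. Section \ref{Entropy} uses entropy to show that, unless $f(\ell)/\ell$ decays, the quotient operation produces exactly such a forbidden configuration.

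Subspace polynomials were introduced into the study of dispersers by Ben-Sasson and Kopparty \cite{BK}. They used the coefficients of these polynomials to construct specially designed dispersers for dimension about $n^{4/5}$. We use instead the factorization into linear forms, which also underlies the discrete logarithm algorithm of \cite{BGJT}. Our deepest input is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. The use of Kneser's theorem in Lemma \ref{Window} follows the proof of Freiman's $3k-4$ theorem by Lev and Smeliansky \cite{LS}.

\section{Additive polynomials and monochromatic subspaces}\label{Additive}

Here we collect the two properties of $\cF_\ell$ that we need, together with a counting lemma.

\subsection{Additive polynomials}
Let $\cP=F\{\tau\}$ be the ring of additive polynomials under composition, where $\tau(x)=x^p$, so that $\tau\lambda=\lambda^p\tau$ for $\lambda\in F$. For nonzero $A\in\cP$, write $\deg A$ and $v(A)$ for the largest and smallest exponents of $\tau$ in $A$. Let $\cP_K$ be the set of elements of degree at most $K$. The ring $\cP$ embeds in the division rings $F((\tau))$ and $F((\tau^{-1}))$, to which $v$ and $\deg$ respectively extend.

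The kernel of a nonzero $A$ has dimension at most $\deg A$. Hence evaluation at $K+1$ linearly independent points is an $F$-linear isomorphism $\cP_K\to F^{K+1}$. For a subspace $U$, the \emph{subspace polynomial}
\[L_U(X)=\prod_{u\in U}(X+u)\]
is a monic element of $\cP$ of degree $\dim U$ and valuation $0$, with kernel $U$.

\subsection{Monochromatic subspaces}
The set $\cF_\ell$ is stable under $\mathrm{GL}_\ell(\F_p)$, and subspaces of monochromatic spaces are monochromatic. In particular $f$ is subadditive.

\begin{lemma}\label{Quotient}
If $(u_1,\dots,u_k,x_1,\dots,x_j)\in\cF_{k+j}$ and $U$ is the span of the $u_i$, then $(L_Ux_1,\dots,L_Ux_j)\in\cF_j$.
\end{lemma}
\begin{proof}
The $L_Ux_i$ are linearly independent. Let $V$ be the span of the whole tuple, and suppose $\chi=\zeta$ on $a+V$. The product formula shows that $\chi=\zeta^{|U|}$ on $L_Ua+L_UV$.
\end{proof}

\begin{lemma}\label{Weil}
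If $\ell\ge50\log n$, then $f(\ell)\le0.6\,\ell n$.
\end{lemma}
\begin{proof}
We use the moment method of Davenport and Erd\H{o}s. Let $W$ have dimension $s=\lceil2\log n\rceil+1$, and expand $\sum_{a\in F}|\sum_{w\in W}\chi(a+w)|^{2n}$. There are at most $n^{2n}|W|^n$ tuples in $W^{2n}$ in which no entry occurs exactly once. Every other tuple contributes at most $2np^{n/2}$, by Weil's bound. Since $|W|\ge pn^2$, at most $3np^{n/2}$ elements $a$ are such that $\chi$ is constant on $a+W$.

Given $(y_1,\dots,y_\ell)\in\cF_\ell$, take $W=\langle y_1,\dots,y_s\rangle$. For a suitable $a$, the elements $a,a+y_{s+1},\dots,a+y_\ell$ all have this property. Thus $f(\ell)\le sn+\ell(n/2+\log3n)\le0.6\,\ell n$.
\end{proof}

\subsection{A counting lemma}
For subspaces $S,T\subset F$ and $A\in\cP$, define the \emph{defect}
\[\rho(A;S,T)=\dim S-\dim\{x\in S:Ax\in T\}.\]
It is subadditive in $A$, and $\rho(BA;S,U)\le\rho(A;S,T)+\rho(B;T,U)$.

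By an \emph{$N$-parameter family} in $\cP_K$ we mean the image of a map $F^N\to\cP_K$ in which each coefficient has the form $\sum_kE_k(\lambda_k)$, with $E_k\in\cP_K$. For example, $\cP_K$ itself has $K+1$ parameters.

\begin{lemma}\label{Counting}
Let $1\le N\le K+1$, $K\ge1$ and $\dim S\ge r+K+1$. An $N$-parameter family in $\cP_K$ contains at most
\[p^{N\dim T+(K+1)r+O(K^3)}\]
elements $A$ with $\rho(A;S,T)\le r$.
\end{lemma}
\begin{proof}
Choose $x_0,\dots,x_K\in S$ uniformly at random. For each such $A$, with probability at least $\frac14p^{-(K+1)r}$ the $x_i$ are linearly independent and every $Ax_i$ lies in $T$. It therefore suffices to fix independent $x_i$ and show that at most $p^{N\dim T+O(K^3)}$ members of the family map them all into $T$.

Write $Ax_i=\sum_kE_{ik}(\lambda_k)$ with $E_{ik}\in\cP_K$. Any $N+1$ rows of the matrix $(E_{ik})$ satisfy a nontrivial relation $\sum_iG_iE_{ik}=0$ with $G_i\in\cP_{NK}$, because this is a system of $N(NK+K+1)$ linear equations over $F$ in $(N+1)(NK+1)$ unknowns. If $G_i\ne0$, the other $N$ values determine $Ax_i$ up to $p^{NK}$ choices. Discard rows in this way until $N$ remain. There are at most $|T|^N$ choices for the remaining values, and all $K+1$ values together determine $A$.
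\end{proof}

\section{Polynomials which nearly preserve subspaces}\label{Rigid}

If $S$ and $T$ have dimension about $h$, then Lemma \ref{Counting} allows about $p^{Kh}$ polynomials of degree at most $K$ and small defect. A subfield would attain this bound. In this section we show that in prime degree it cannot be nearly attained along a chain of subspaces.

Given a positive integer $J$ and subspaces $S_0,\dots,S_{12}$, put
\[\cH_{ab}(r)=\{A\in\cP_{(b-a)J}:\rho(A;S_a,S_b)\le r\}\qquad(0\le a<b\le12).\]

\begin{theorem}\label{Rigidity}
There is an absolute constant $\eta>0$ with the following property. Suppose that
\begin{equation}\label{range}
h\le0.6n,\qquad n\le\eta Jh,\qquad J^2\le\eta h.
\end{equation}
Then there are no subspaces $S_0,\dots,S_{12}$ with $|\dim S_a-h|\le\eta h$ such that every $\cH_{ab}(\eta h)$ has at least $p^{(1-\eta)(b-a)Jh}$ elements, including one of valuation $0$.
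\end{theorem}

For the rest of the section, suppose that such subspaces exist and that $\eta$ is small. We write $x\approx y$ for $x=y+O(\eta Jh)$. By \eqref{range} we have $J\ge1/\eta$, and each of $n$, $h$, $J^3$ is $\approx0$.

\subsection{Linearity}

\begin{lemma}\label{Gap}
For $0\le a<b\le4$, every element of $\cH_{ab}:=\cH_{ab}(h/10)$ has defect $O(\eta h)$.
\end{lemma}
\begin{proof}
Take nonzero $A\in\cH_{ab}$ and $A_0\in\cH_{ab}(\eta h)$, and put $c=b+8$. For $B,B'\in\cH_{bc}(\eta h)$, the polynomial $BA+B'A_0$ lies in $\cH_{ac}(h/10+3\eta h)$. By Lemma \ref{Counting} this set has at most $p^{14Jh}$ elements, while there are more than $p^{15Jh}$ pairs $(B,B')$. Hence $B_1A=B_2A_0$ for some nonzero $B_1,B_2\in\cH_{bc}(2\eta h)$.

Let $T=\{x\in F:B_1x\in S_c\}$. Then $\rho(A;S_a,T)\le3\eta h$. Also $\dim T\le(1+\eta)h+8J$ and $\dim(T\cap S_b)\ge(1-3\eta)h$, so $T\cap S_b$ has codimension $O(\eta h)$ in $T$. The lemma follows.
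\end{proof}

From now on all indices are at most $4$. By Lemmas \ref{Gap} and \ref{Counting}, each $\cH_{ab}$ is a vector space over $\F_p$, and
\[\cH_{bc}\cH_{ab}\subset\cH_{ac},\qquad\dim\cH_{ab}\approx(b-a)Jh.\]
Moreover, for every $N$-parameter family $\mathcal G$ in $\cP_{(b-a)J}$ we have
\begin{equation}\label{param}
\dim(\cH_{ab}\cap\mathcal G)\le Nh+O(\eta Jh).
\end{equation}
In particular, a subspace of $\cH_{a,a+1}$ of dimension $\approx Jh$ contains an element of degree at least $0.95J$.

\subsection{Valuations}
Let $\cH_{ab}^{s}$ be the subspace of elements of $\cH_{ab}$ of valuation at least $s$. Let $C_{ab}(s)\subset F$ be the space of their coefficients of $\tau^s$, and put
\[G_{ab}=\bigoplus_sC_{ab}(s)\tau^s.\]
Then $\dim G_{ab}=\dim\cH_{ab}$, $G_{bc}G_{ab}\subset G_{ac}$ and $C_{ab}(0)\ne0$.

Choose nonzero $P\in\cH_{01}$ and $P'\in\cH_{12}$ of maximal valuations $m$ and $m'$. Note that $1\le m\le J$. The image of $\cH_{01}$ modulo $\tau^m$ has dimension at least $\dim\cH_{01}-n$. Multiplying on the left by an element of valuation $0$, we get the same lower bound for the image of $\cH_{0c}$. Therefore
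\begin{equation}\label{divisible}
\cH_{1c}P\subset\cH_{0c}^m,\quad\text{and both have dimension}\approx(c-1)Jh\qquad(2\le c\le4).
\end{equation}
In the same way $P'\cH_{01}\subset\cH_{02}^{m'}$, and both have dimension $\approx Jh$.

\begin{lemma}\label{Monomial}
We have $\deg P\le m+O(\eta J)$ and $\sum_{m'-m\le s\le m'}\dim C_{12}(s)\approx Jh$.
\end{lemma}
\begin{proof}
One of $\cH_{02}^m$ and $\cH_{02}^{m'}$ contains the other, so $\cH_{12}P\cap P'\cH_{01}$ has dimension $\approx Jh$. If $BP=P'A\ne0$ lies in this intersection, then $m'-m\le v(B)\le m'$. This proves the second claim.

Each such $A$ maps $\ker P$ into $\ker P'$, with kernels taken in $\overline F$. The linear maps between these kernels form a space of dimension at most $J^2$. Hence a subspace of $\cH_{01}$ of dimension $\approx Jh$ vanishes on $\ker P$. Write $P=\tau^mP_0$, where $P_0$ is separable of degree $k=\deg P-m$. By division with remainder, that subspace lies in $\cP_{J-k}P_0$, a family with $J-k+1$ parameters. Now \eqref{param} gives $k=O(\eta J)$.
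\end{proof}

We need two addition theorems. Kneser's theorem \cite{Kn} states that $|X+Y|\ge|X|+|Y|-|\Sigma|$ for nonempty subsets of a finite abelian group, where $\Sigma$ is the stabilizer of $X+Y$. Its linear analogue is due to Hou, Leung and Xiang \cite{HLX}. Since $n$ is prime, it states that the products of elements of two nonzero subspaces $C,C'\subset F$ span a space of dimension at least $\min(n,\dim C+\dim C'-1)$.

\begin{lemma}\label{Window}
There is a divisor $e$ of $m$ with $mn/e\approx Jh$ such that:
\begin{enumerate}
\item all nonzero elements of $\cH_{02}$, $\cH_{03}$ and $\cH_{23}$ have valuation divisible by $e$;
\item there are multiples $\alpha,\beta$ of $e$ in $[0,2J]$, with $\beta-\alpha\ge1.96m$, such that $C_{02}(s)=F$ for every multiple $s$ of $e$ in $[\alpha,\beta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[X_{ab}=\{(s\bmod m,\ u\bmod n):s\ge0,\ 0\le u<\dim C_{ab}(s)\}\subset\Z/m\times\Z/n.\]
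Each $X_{ab}$ contains $0$, and the linear addition theorem gives $X_{bc}+X_{ab}\subset X_{ac}$. We have $|X_{01}|\approx Jh$, and $|X_{12}|\approx Jh$ by Lemma \ref{Monomial}.

Choose nonzero monomials $\pi_0,\pi\in G_{01}$ of degrees $0$ and $m$. The quotient $\cP/\cP(\pi-\pi_0)$ is graded by $\Z/m$, and $F\tau^s$ maps isomorphically onto its piece of degree $s\bmod m$. So the image of $G_{04}$ has dimension at least $|X_{04}|$. The subspace $G_{14}(\pi-\pi_0)$ of $G_{04}$ maps to zero, whence
\[|X_{04}|\le\dim G_{04}-\dim G_{14}\approx Jh.\]
Since $X_{12}\subset X_{14}$, the sets $X_{01}$, $X_{14}$ and $X_{01}+X_{14}$ all have size $\approx Jh$. By Kneser's theorem, so does the stabilizer $\Sigma$ of the sum. The sum is therefore a single coset, and equals $\Sigma$. As $m<n$, $n$ is prime and $|\Sigma|>m$, we have $\Sigma=(e\Z/m)\times\Z/n$ with $e\mid m$ and $mn/e\approx Jh$. All degrees occurring in $G_{01}$ and $G_{14}$ are multiples of $e$, and hence so are those in $G_{12}$, $G_{23}$ and $G_{34}$.

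Suppose $G_{03}$ contains a nonzero monomial $\xi$ of degree not divisible by $e$. Let $\pi_1\in G_{14}$ be a nonzero constant, and let $G'$ be the part of $G_{01}$ in degrees below $m$. The subspaces $G_{34}\xi$, $G_{14}\pi$ and $\pi_1G'$ of $G_{04}$ occupy disjoint sets of degrees, and have total dimension $\approx5Jh$. This is impossible, so (1) holds for $\cH_{03}$, and hence for $\cH_{02}$.

For (2), note that $m/e\ge1/(2\eta)$. Comparing dimensions, we see that $\dim C_{01}(s)>n/2$ for all but $O(\eta m/e)$ multiples $s$ of $e$ in $[0,m]$. The same holds for $C_{12}(s)$ on $[m'-m,m']$. Choose a multiple $m_0$ of $e$ in $[0.98m,0.99m]$, and put $\alpha=m'-m_0$ and $\beta=m'+m_0$. Every multiple $s$ of $e$ in $[\alpha,\beta]$ is a sum of multiples of $e$ from these two intervals in at least $0.01m/e$ ways. For one of these, both coefficient spaces have dimension greater than $n/2$, and so $C_{02}(s)=F$. This also forces $0\le\alpha<\beta\le2J$.
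\end{proof}

Put $\cN=\cH_{02}^\alpha$. Lemma \ref{Window} gives
\begin{equation}\label{large}
\dim\cN\ge1.95Jh.
\end{equation}

\begin{lemma}\label{Stable}
Let $B,B'\in\cH_{23}$ be nonzero, with $v(B')\ge v(B)$. For every $A\in\cN$ there is $A_1\in\cN$ with $v(B^{-1}B'A-A_1)\ge\beta$.
\end{lemma}
\begin{proof}
For any $A_1\in\cN$, the element $B^{-1}B'A-A_1=B^{-1}(B'A-BA_1)$ has valuation at least $\alpha$. By Lemma \ref{Window}(1), this valuation is infinite or divisible by $e$. If it is less than $\beta$, then Lemma \ref{Window}(2) lets us cancel the lowest term by changing $A_1$. Repeat.
\end{proof}

\subsection{Proof of Theorem \ref{Rigidity}}
We distinguish two cases.

\emph{Case 1: $m>2J/3$.} Since $mn/e\approx Jh$ and $h\le0.6n$, we have $e\ge2$. As $\dim\cH_{23}>J+1$, some $C_{23}(s)$ has dimension at least $2$. So there are $B,B'\in\cH_{23}$ such that $x=B^{-1}B'$ is a unit of $F[[\tau]]$ with constant term $\lambda\notin\F_p$. Note that $\F_p[\lambda]=F$.

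We work in the finite ring $F[[\tau]]/(\tau^\beta)$. By Lemma \ref{Stable}, the image $\overline{\cN}$ of $\cN$ is stable under left multiplication by $x$. It is therefore stable under $y=x^{p^{n\beta}}$, which has constant term $\lambda$ and satisfies $y^{p^n-1}=1$. The element
\[g=\sum_{i=0}^{p^n-2}y^i\lambda^{-i}\]
has constant term $-1$ and satisfies $yg=g\lambda$. Thus $g^{-1}\overline{\cN}$ is a left $F$-vector space. By Lemma \ref{Window}, its dimension over $F$ is $(\beta-\alpha)/e\le\beta/2$.

Let $A_1,A_2,\dots$ be a basis of this space. Every element of $\cN$ is congruent modulo $\tau^\beta$ to some $g\sum\lambda_kA_k$ with $\lambda_k\in F$. Taking the coefficients of $\tau^\beta,\dots,\tau^{2J}$ as further parameters, we see that $\cN$ lies in a family in $\cP_{2J}$ with at most
\[2J+1-\beta/2\le2J+1-0.98m\le1.4J\]
parameters. This contradicts \eqref{param} and \eqref{large}.

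\emph{Case 2: $m\le2J/3$.} By Lemma \ref{Monomial}, $\deg P\le0.7J$. We claim that
\begin{equation}\label{drop}
\deg A\le cJ-J/4\qquad\text{for }A\in\cH_{0c}^m,\quad c\in\{2,3\}.
\end{equation}
Indeed, by \eqref{divisible}, the $B\in\cH_{c,c+1}$ with $BA\in\cH_{1,c+1}P$ form a space of dimension $\approx Jh$. One of them has degree at least $0.95J$, so $\deg A\le cJ+0.7J-0.95J$.

Let $i$ be the largest integer such that the coefficients of $\tau^i$ in $\mathcal K=\cH_{23}\cap\cP_i$ form a space of dimension at least $2$. Then $\mathcal K\cap\cP_{i-1}$ has codimension at most $J+n$ in $\cH_{23}$, so it contains some $B''$ of degree at least $0.95J$. A vector space is not a union of two proper subspaces, so we can choose $B\in\mathcal K$ of degree $i$ whose valuation is minimal in $\mathcal K$. Choose also $B'\in\mathcal K$ of degree $i$ whose leading coefficient is not an $\F_p$-multiple of that of $B$.

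Embed $\cP$ diagonally in $F((\tau))\times F((\tau^{-1}))$. We apply $v$ to the first component and $\deg$ to the second. Put
\[x=B^{-1}B',\qquad z=B^{-1}B'',\qquad\mathcal I=\{w:v(w)\ge\beta,\ \deg w\le1.8J\}.\]
Both $x$ and $z$ have $v\ge0$ and $\deg\le0$, so left multiplication by them preserves $\mathcal I$. It also preserves $\cN+\mathcal I$. To see this for $x$, take $A$ and $A_1$ as in Lemma \ref{Stable}. Then $B'A-BA_1\in\cH_{03}^m$, so \eqref{drop} gives $\deg(xA-A_1)\le2.75J-0.95J$, and $xA-A_1\in\mathcal I$. The same argument applies to $z$.

Now define
\[z_0=z,\qquad z_{k+1}=z_kx-x^{p^k}z_k.\]
Each $z_k$ preserves $\cN+\mathcal I$. If $v(z_k)\ge k$, then the terms in $\tau^k$ cancel and $v(z_{k+1})\ge k+1$. Hence $v(z_\beta)\ge\beta$.

In the second component, $x$ has degree $0$ and leading coefficient $\lambda\notin\F_p$, while $\deg z=-s$ with $0<s\le0.05J$. Passing from $z_k$ to $z_{k+1}$ multiplies the coefficient of $\tau^{-s}$ by $\lambda^{p^{-s}}-\lambda^{p^k}$. For $k<\beta$ this is nonzero, because $0<k+s<n$. Hence $\deg z_\beta=-s$.

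By \eqref{param} and \eqref{large}, there is $A\in\cN$ with $\deg A\ge1.94J$. Write $z_\beta A\in A_1+\mathcal I$ with $A_1\in\cN$. Then $v(A_1)\ge\beta\ge m$, so $\deg A_1\le1.75J$ by \eqref{drop}. It follows that $\deg(z_\beta A)\le1.8J$. But $\deg(z_\beta A)=\deg A-s\ge1.89J$. This contradiction completes the proof. \qed

\section{Decay of the number of monochromatic subspaces}\label{Entropy}

We now apply Theorem \ref{Rigidity} to the function $\varphi(\ell)=f(\ell)/\ell$. Implied constants in this section depend only on $p$.

\begin{proposition}\label{Decay}
There is $\delta=\delta(p)>0$, the reciprocal of an integer, such that the following holds with $R=60/\delta$. If $j\ge50\log n$ and $Rj\le n^{1/5}$, then
\[\varphi(Rj)\le\max\left(\frac{\varphi(j)}{1+\delta},\ \frac nj\right).\]
\end{proposition}

\subsection{Entropy}
Write $H$ for entropy and $I$ for mutual information. For random variables $X,Y$ in a finite vector space over $\F_p$, put
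\[d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),\]
where $X',Y'$ are independent copies. Put $\sigma(X)=d[X;X]$, and let $\sigma(X\mid\omega)$ be the average of $\sigma$ over the conditional laws of $X$ given $\omega$. Ruzsa's triangle inequality gives $0\le\sigma(X)\le2d[X;Y]$. We need three further facts.

First, the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT1} concerns jointly distributed $X,Y$. It bounds the average distance between their conditional laws given $X+Y$ by $3I(X;Y)+2H(X+Y)-H(X)-H(Y)$. Hence
\begin{equation}\label{BSG}
\sigma(X\mid X+Y)\le6I(X;Y)+4H(X+Y)-2H(X)-2H(Y).
\end{equation}

Second, for $X=(X_1,\dots,X_k)$, the chain rule gives $H(X-X')\ge\sum_iH(X_i-X_i'\mid X_{<i},X'_{<i})$, where $X'$ is an independent copy. Subtracting $H(X)$ and using the triangle inequality, we obtain a form of the fibring lemma of \cite{GGMT1}:
\begin{equation}\label{fibre}
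\sum_i\sigma(X_i\mid X_{<i})\le2\sigma(X).
\end{equation}

Third, the polynomial Freiman--Ruzsa theorem \cite[Theorem 1.3]{GGMT2} provides a subspace $T$ with $d[X;U_T]=O(\sigma(X))$, where $U_T$ is uniform on $T$. We have $d[X;U_T]=H(X\bmod T)+\frac12(\dim T-H(X))$ and $H(X)\le H(X\bmod T)+\dim T$. Therefore
\begin{equation}\label{PFR}
H(X\bmod T)+|\dim T-H(X)|=O(\sigma(X)).
\end{equation}

\subsection{A random monochromatic subspace}
Let $\delta$ be small, and suppose that Proposition \ref{Decay} fails for some $j$. Put $J=j/\delta$ and $h=\varphi(60J)$. Then $h>n/j$, and $h\le0.6n$ by Lemma \ref{Weil}. So \eqref{range} holds with $\delta$ in place of $\eta$. By subadditivity,
\begin{equation}\label{upperf}
f(k)\le(1+\delta)kh\qquad\text{whenever }j\mid k.
\end{equation}

Let $(u_1,\dots,u_{12J},x_1,\dots,x_{48J})$ be uniform in $\cF_{60J}$. We write $u=(u_1,\dots,u_{12J})$ and $x=(x_1,\dots,x_{18J})$. Let $L_a$ be the subspace polynomial of $\langle u_1,\dots,u_{aJ}\rangle$, and let $M_{ab}$ be that of $\langle L_au_{aJ+1},\dots,L_au_{bJ}\rangle$. Thus $L_b=M_{ab}L_a$. Put
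\[M=L_{12},\qquad z_i=Mx_i,\qquad\bz=(z_1,\dots,z_j).\]

By Lemma \ref{Quotient} and \eqref{upperf}, $M_{ab}$ takes its values in a fixed set $\mathcal Q_{ab}$ with
\begin{equation}\label{Q}
\log|\mathcal Q_{ab}|\le(1+\delta)(b-a)Jh.
\end{equation}
For the same reason, when $j\mid k$, any $k$ of the variables $L_ax_i$ have joint entropy at most $(1+\delta)kh$. The successive conditional entropies of an exchangeable sequence are non-increasing, so
\begin{equation}\label{upper}
H(L_ax_i\mid L_ax_1,\dots,L_ax_j)\le(1+\delta)h\qquad(i>j).
\end{equation}

The full tuple has entropy $60Jh$, and its first half has entropy at most $30(1+\delta)Jh$. By the same monotonicity,
\begin{equation}\label{lower}
\text{each coordinate has entropy at least $(1-\delta)h$ given any $30J$ others.}
\end{equation}
Since $M$ determines $u$ up to $p^{144J^2}$ choices, it follows that
\begin{equation}\label{M}
H(M\mid x)\ge12Jh-O(\delta Jh).
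\end{equation}
As $M=M_{b,12}M_{ab}M_{0a}$, we deduce from \eqref{Q} that
\begin{equation}\label{Mab}
H(M_{ab}\mid M_{b,12})\ge(b-a)Jh-O(\delta Jh).
\end{equation}

For $i>j$, let $\iota_i$ be minus the logarithm of the conditional probability, given $\bz$, of the value taken by $z_i$.

\begin{lemma}\label{Tail}
We have $\E\max(h-\iota_i,0)=O(\sqrt\delta h)$.
\end{lemma}
\begin{proof}
Let $\Gamma=\Gamma(\bz)$ be the set of values of $z_i$ with conditional probability at least $p^{-(1-\sqrt\delta)h}$. Then $\log|\Gamma|\le(1-\sqrt\delta)h$. It suffices to show that $z_i\in\Gamma$ with probability $O(\sqrt\delta)$.

Let $W=\langle z_{j+1},\dots,z_{j+2J}\rangle$. By invariance under $\mathrm{GL}_{60J}(\F_p)$, this probability is the expected proportion of nonzero elements of $W$ which lie in $\Gamma$. It is thus at most $\theta+O(p^{-J})$, where $\theta$ is the probability that $|W\cap\Gamma|>p^J$.

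On that event, $W$ has a basis consisting of $J$ elements of $\Gamma$ and a tuple in $\cF_J$. So on that event the logarithm of the number of possible values of $(z_1,\dots,z_{j+2J})$ is at most
\[f(j)+(1-\sqrt\delta)Jh+f(J)+4J^2\le(2-\sqrt\delta+O(\delta))Jh.\]
Off the event it is at most $f(j+2J)\le(2+O(\delta))Jh$. The entropy of this tuple is therefore at most $(2-\theta\sqrt\delta+O(\delta))Jh$. On the other hand, conditioning on $u$ and using \eqref{lower} and $\dim\ker M=12J$, we see that it is at least $(2-O(\delta))Jh$. Hence $\theta=O(\sqrt\delta)$.
\end{proof}

\begin{lemma}\label{Subspace}
On an extension of the probability space there are a fixed index $i>j$, a random variable $\omega$ and a subspace $T$ determined by $\omega$, with the following properties. Given $(\bz,z_i)$, the variable $\omega$ is independent of the random tuple. Moreover
\[I(\omega;z_i\mid\bz)=O(\delta h),\quad H(z_i\bmod T\mid\omega)=O(\delta h),\quad\E|\dim T-h|=O(\sqrt\delta h).\]
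\end{lemma}
\begin{proof}
Split $(z_1,\dots,z_{18J})$ into consecutive blocks $Z_1,Z_2,Z_3$ of length $6J$. Given $x$, any two blocks determine the monic polynomial $M$, by an affine bijection. Hence
\[Z_3=\Phi_1Z_1+\Phi_2Z_2+\phi,\]
where $\Phi_1,\Phi_2\in\mathrm{GL}_{6J}(F)$ and $\phi\in F^{6J}$ depend only on $x$. Each block has entropy at most $6(1+\delta)Jh$. By \eqref{M}, any two have joint entropy at least $12Jh-O(\delta Jh)$ given $x$. Apply \eqref{BSG} to $\Phi_1Z_1$ and $\Phi_2Z_2+\phi$, conditionally on $x$. This gives
\[\sigma(Z_1\mid x,Z_3)=O(\delta Jh).\]

Put $\omega_i=(x,Z_3,z_1,\dots,z_{i-1})$. By \eqref{fibre} and the chain rule,
\[\sum_{i\le6J}\sigma(z_i\mid\omega_i)=O(\delta Jh),\qquad\sum_{i\le6J}H(z_i\mid\omega_i)\ge6Jh-O(\delta Jh).\]
In the second sum the first $j$ terms contribute $O(\delta Jh)$, and each other term is at most $(1+\delta)h$ by \eqref{upper}. Averaging, we find $i>j$ with
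\[\sigma(z_i\mid\omega_i)=O(\delta h),\qquad H(z_i\mid\omega_i)\ge h-O(\delta h).\]
In particular $I(\omega_i;z_i\mid\bz)=O(\delta h)$.

Let $\Delta$ be the entropy of the conditional law of $z_i$ given the value of $\omega_i$. Applying \eqref{PFR} to each such law gives $T=T(\omega_i)$ with
\[H(z_i\bmod T\mid\omega_i)+\E|\dim T-\Delta|=O(\delta h).\]
The difference $\E(\iota_i\mid\omega_i)-\Delta$ is a relative entropy. It is therefore nonnegative, and its mean is $I(\omega_i;z_i\mid\bz)$. Lemma \ref{Tail} now gives $\E\max(h-\Delta,0)=O(\sqrt\delta h)$. Since $\E\Delta\le(1+\delta)h$, we get $\E|\Delta-h|=O(\sqrt\delta h)$.

Thus $\omega_i$ satisfies the three estimates. They depend only on the joint law of $(\omega_i,\bz,z_i)$. So we may let $\omega$ be a fresh sample from the conditional law of $\omega_i$ given $(\bz,z_i)$.
\end{proof}

\subsection{Proof of Proposition \ref{Decay}}
Define random subspaces
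\[S_b=\{s\in F:M_{b,12}s\in T\}\qquad(0\le b\le12).\]
Then $|\dim S_b-\dim T|\le12J$. Also $S_a$ is the preimage of $S_b$ under $M_{ab}$, so $M_{ab}$ is an element of $\cH_{ab}(0)$ of valuation $0$.

Fix $a<b$, and put
\[y=L_ax_i,\qquad\mathbf y=(L_ax_1,\dots,L_ax_j),\qquad\Omega=(M_{b,12},\omega,\mathbf y).\]
Note that $\Omega$ determines $S_b$. We claim that
\begin{align}
H(y\mid\Omega)&\le(1+\delta)h,\label{e1}\\
H(y\mid\Omega,M_{ab})&\ge h-O(\delta h),\label{e2}\\
H(M_{ab}y\bmod S_b\mid\Omega)&=O(\delta h),\label{e3}\\
H(M_{ab}\mid\Omega,y)&\ge(b-a)Jh-O(\delta Jh).\label{e4}
\end{align}
The first follows from \eqref{upper}. For the second, \eqref{lower} gives $H(y\mid u,x_1,\dots,x_j)\ge(1-\delta)h-12J$. Since $(u,x_1,\dots,x_j)$ determines $\bz$, conditioning further on $\omega$ costs at most $I(\omega;z_i\mid\bz)$. The third follows from Lemma \ref{Subspace}, as $M_{b,12}$ embeds $F/S_b$ in $F/T$. For the fourth, condition \eqref{Mab} on $(\mathbf y,y,\bz,z_i)$, which has entropy $O(jh)=O(\delta Jh)$. After this, conditioning on $\omega$ costs nothing.

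Let $M'$ be a fresh sample from the conditional law of $M_{ab}$ given $(\Omega,y)$. By conditional independence, \eqref{e1} and \eqref{e2},
\[I(y;M_{ab},M'\mid\Omega)\le2I(y;M_{ab}\mid\Omega)=O(\delta h).\]
Hence $H(y\mid\Omega,M_{ab},M')\ge h-O(\delta h)$. Given $(\Omega,M_{ab},M')$, the classes of $M_{ab}y$ and $M'y$ modulo $S_b$ determine $y$ modulo
\[S'=\{s\in S_a:M's\in S_b\}.\]
Both classes have conditional entropy $O(\delta h)$ by \eqref{e3}, so $\E\dim S'\ge h-O(\delta h)$. The defect $\rho_{ab}=\rho(M';S_a,S_b)$ therefore has mean $O(\sqrt\delta h)$.

Next, $(u,\omega)$ determines $S_a$ and $S_b$, and $M'$ lies in $\cH_{ab}(\rho_{ab})\cap\mathcal Q_{ab}$. As $\rho_{ab}$ takes at most $n+1$ values,
\[\E\log|\cH_{ab}(\rho_{ab})\cap\mathcal Q_{ab}|+\log(n+1)\ge H(M'\mid u,\omega)\ge H(M_{ab}\mid\Omega,y).\]
By \eqref{Q} and \eqref{e4}, the random variable
\[\epsilon_{ab}=(1+\delta)(b-a)h-J^{-1}\log|\cH_{ab}(\rho_{ab})\cap\mathcal Q_{ab}|\]
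is nonnegative and has mean $O(\delta h)$.

Carry this out for every pair $a<b$. The sum of $|\dim T-h|$ and of all the $\rho_{ab}$ and $\epsilon_{ab}$ has mean $O(\sqrt\delta h)$, so it is $O(\sqrt\delta h)$ for some outcome. If $\delta$ is small enough in terms of $p$, the subspaces $S_0,\dots,S_{12}$ for this outcome contradict Theorem \ref{Rigidity}. \qed

\section{Proofs of Theorems \ref{Main} and \ref{Count}}\label{Proof}

It remains to iterate Proposition \ref{Decay}.

\begin{proof}[Proof of Theorem \ref{Count}]
Put $j_k=R^k\lceil50\log n\rceil$. By Proposition \ref{Decay} and induction, $\varphi(j_k)\le n(1+\delta)^{-k}$ whenever $j_k\le n^{1/5}$. Suppose that $j_k\le\ell<j_{k+1}$. An $\ell$-tuple is covered by at most $2\ell/j_k$ subtuples of length $j_k$, so
\[f(\ell)\le2\ell n(1+\delta)^{-k}.\]
This is the required bound, with $\gamma=\log(1+\delta)/\log R$. For $\ell<j_0$ the trivial bound suffices.
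\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $\kappa=\gamma/6$ and $\ell=\lfloor n^{1/5}\rfloor$. Suppose that $\chi$ takes only one nonzero value on an affine subspace of dimension $d\ge n^{1-\kappa}$. Passing to a hyperplane in it which avoids $0$, we obtain a monochromatic subspace of dimension $d-1$. Every independent $\ell$-tuple in this subspace belongs to $\cF_\ell$, so $f(\ell)\ge\ell(d-2)$. Theorem \ref{Count} then gives $d=O(n^{1-\gamma/5}(\log n)^\gamma)$, which is false for large $n$.
\end{proof}

Theorem \ref{Count} also applies to sets with no assumed linear structure.

\begin{corollary}
For each $\varepsilon>0$ there is $C'=C'(p,\varepsilon)$ such that the following holds for large prime $n$. If $B\subset F$, $|B|\ge|F|^\varepsilon$ and $k\ge C'\log n$, then $\chi$ is not constant on the $k$-fold sumset $B+\dots+B$.
\end{corollary}
\begin{proof}
Choose $\ell=O_{p,\varepsilon}(\log n)$ with $f(\ell)\le\varepsilon\ell n/2$, and fix $b_0\in B$. If $k\ge(p-1)\ell$, the sumset contains $kb_0+\langle b_1-b_0,\dots,b_\ell-b_0\rangle$ for all $b_1,\dots,b_\ell\in B$. If $\chi$ were constant on it, we would have $|\cF_\ell|\ge(|B|-p^\ell)^\ell$, which is too large.
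\end{proof}

\section{Composite degrees and cancellation}\label{Limits}

We close by describing two limitations of Theorem \ref{Main}.

\subsection{Composite degrees}
Every proper subfield of $F$ carries a nontrivial character of $F^\times$ which is trivial on its nonzero elements. So Theorem \ref{Main} fails for composite $n$ having a proper divisor of size at least $n^{1-\kappa}$. Our proof uses the primality of $n$ only in Section \ref{Rigid}: in Lemma \ref{Window}, and to ensure that each $\lambda\notin\F_p$ generates $F$. Even for prime $n$ our exponent is presumably far from the truth, since a random function is constant only on affine subspaces of dimension $O(\log n)$.

\subsection{Cancellation}
One expects $\sum_{x\in A}\chi(x)=o(|A|)$ for the subspaces $A$ in Theorem \ref{Main}, and we do not prove this. Lemma \ref{Quotient} multiplies $|U|$ values of $\chi$ together, so it preserves constancy but need not preserve a small bias. The method does give the following.

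\begin{proposition}
For each $\varepsilon>0$ there is $C'=C'(p,\varepsilon)$ such that the following holds for large prime $n$. If $A$ is an affine subspace of dimension $d\ge\varepsilon n$ and $\zeta\in\mathbb C$, then $\chi(x)\ne\zeta$ for at least $n^{-C'}|A|$ elements $x\in A$.
\end{proposition}
\begin{proof}
Choose $\ell=O_{p,\varepsilon}(\log n)$ with $f(\ell)\le\varepsilon\ell n/2$. Suppose that $\chi\ne\zeta$ on a proportion at most $p^{-\ell}/4$ of $A$. Choose $a\in A$ and $y_1,\dots,y_\ell\in A-A$ uniformly and independently. With probability at least $1/2$, the $y_i$ are linearly independent and $\chi=\zeta$ on $a+\langle y_1,\dots,y_\ell\rangle$. Hence $f(\ell)\ge\ell d-1$, a contradiction.
\end{proof}

\end{document}
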